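\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,stmaryrd}
\usepackage[shortlabels]{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{convention*}{Convention}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cZ}{\mathcal{Z}}
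\newcommand{\bfG}{\mathbf{G}}\newcommand{\bfH}{\mathbf{H}}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Emb}{\mathrm{Emb}}\newcommand{\Map}{\mathrm{Map}}
\newcommand{\hAut}{\mathrm{hAut}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Wh}{\mathrm{Wh}}\newcommand{\Top}{\mathrm{Top}}
\newcommand{\rO}{\mathrm{O}}\newcommand{\rL}{\mathrm{L}}\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Coc}{\mathrm{Coc}}\newcommand{\Sur}{\mathrm{Sur}}\newcommand{\Str}{\mathrm{Str}}
\DeclareMathOperator{\hofib}{hofib}\DeclareMathOperator{\rk}{rk}

\title[Finiteness in dimensions greater than four]{Finiteness properties of diffeomorphism groups in all dimensions greater than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact smooth manifold of dimension at least $5$ with finite fundamental group and arbitrary boundary. We prove that $B\Diff_\partial(M)$ and each of its homotopy groups are of finite type. Bustamante, Krannich, and Kupers obtained this for closed manifolds of even dimension. The main new step is to show that concordance spaces of odd-dimensional manifolds have finitely generated homotopy groups in every degree. It follows that the homotopy groups of $\Top(d)$ are finitely generated for all $d\ge5$.
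\end{abstract}

\maketitle
\tableofcontents

\begin{convention*}
Manifolds are smooth, and $\Diff_\partial(M)$ is the group of diffeomorphisms that are the identity near the boundary, which may be empty. A hypothesis on the fundamental group of a disconnected manifold is imposed on each component.
\end{convention*}

The moduli space $B\Diff_\partial(M)$ of a high-dimensional manifold is rarely equivalent to a finite complex. The finiteness condition that one can hope for is the following.

\begin{definition*}
A space is \emph{of finite type} if it has a CW approximation all of whose skeleta are finite. A discrete group is \emph{of finite type} if its classifying space is.
\end{definition*}

By work of Sullivan \cite{Sullivan} and Borel--Serre \cite{BS}, the mapping class group of a closed simply connected manifold of dimension at least $6$ is of finite type. For the higher homotopy groups of $B\Diff_\partial(M)$, surgery and pseudoisotopy theory reach only a range of degrees. Kupers \cite{Kupers} removed this restriction for discs and closed $2$-connected manifolds of dimension $d\ne4,5,7$. Bustamante, Krannich, and Kupers \cite[Theorem A]{BKK} then showed that $B\Diff(M)$ and its homotopy groups are of finite type if $M$ is closed, has finite fundamental group, and has \emph{even} dimension $d\ge6$.

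They left two cases open: odd dimensions, where they expected the same result for $d\ge7$, and mapping class groups of manifolds with boundary. Kupers \cite{KupersMCG} treated the second under simple connectivity hypotheses and asked for the general statement. The first is part of a conjecture, recorded in Konno's survey \cite{Konno}, that finite generation holds in every dimension other than $4$. We settle both cases, and include dimension $5$.

\begin{atheorem}\label{thm:main}
Let $M$ be a compact manifold of dimension $d\ge5$ with finite fundamental group. Then $B\Diff_\partial(M)$ is of finite type, and so is each of its homotopy groups.
\end{atheorem}

Nothing is assumed about $\partial M$. Passing to cellular chains gives:

\begin{acorollary}
For $M$ as in Theorem~\ref{thm:main} and any local system $A$ of finitely generated abelian groups, $H_k(B\Diff_\partial(M);A)$ and $H^k(B\Diff_\partial(M);A)$ are finitely generated for all $k$.
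\end{acorollary}

\begin{remark*}
To our knowledge, Theorem~\ref{thm:main} is new even for $M=D^5$. Its consequences for $\Top(d)$, homeomorphism groups, and embedding spaces are given in Section~\ref{sec:variants}.
\end{remark*}

\subsection*{Concordance spaces}
Let $C(M)$ be the group of diffeomorphisms of $M\times I$ that are the identity near $M\times\{0\}\cup\partial M\times I$. We prove the following together with Theorem~\ref{thm:main}.

\begin{atheorem}\label{thm:conc}
For $M$ as in Theorem~\ref{thm:main}, $\pi_k(C(M))$ is a finitely generated abelian group for all $k\ge0$.
\end{atheorem}

The essential case is a product $N=L\times I$ of dimension $2n+1$, for which $BC(N)$ is a monoid. We let it act on a space $|\cH|$ of $(2n+2)$-dimensional cobordisms on $N$, in which removing an $(n+1)$-handle is a continuous motion. Results of Galatius and Randal-Williams in dimensions $2n+1$ and $2n+2$ are used to show that $\pi_k(BC(N))$ has finitely generated image in $H_k(|\cH|;\bZ)$. On the other hand, removing enough handles deforms $|\cH|$ into a space of cobordisms that have only trivial $n$-handles. Filtering by their number shows that $|\cH|\sslash BC(N)$ is of finite type, so the kernel is finitely generated too. No homological stability theorem for odd-dimensional manifolds is needed.

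The idea of playing a stable moduli space against a quotient controlled by embedding calculus is due to Weiss \cite{Weiss} and Kupers \cite{Kupers}. Spaces of manifolds with surgery data appear in \cite{MW,Perlmutter}, and our spaces of trivial handles are relatives of Waldhausen's spaces of tubes \cite{Waldhausen}. The resolutions we use are modelled on those of \cite{GRW14,GRW17,GRW18}. For odd-dimensional discs, Kupers relied on the stable homology of handlebodies \cite{BP}. Lobo Fernandes \cite{LF} has since extended that computation to triads of dimension at least $7$, and he mentions an earlier extension of \cite{BP} to dimension $7$ by Krannich and Kupers. Our argument is independent of these results on handlebodies.

\subsection*{Mapping class groups}
Theorem~\ref{thm:main} includes the statement that $\pi_0(\Diff_\partial(M))$ is of finite type. For this we follow the surgery argument of \cite[Section 2]{BKK}. The additional input is that fixing the boundary and the Pontryagin classes relative to it is an algebraic condition on homotopy automorphisms. Related results on relative homotopy automorphisms of simply connected spaces are in \cite{ES,KupersMCG}.

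\subsection*{On the assumptions}
Neither hypothesis of Theorem~\ref{thm:main} can be dropped. The conclusion fails for some closed simply connected $4$-manifolds \cite{Baraglia} and for high-dimensional tori \cite{HS}. We do not treat topological manifolds that have no smooth structure.

\section{Finiteness properties of groups, spaces, and embeddings}

\subsection{Groups and spaces}
We use the following facts freely. See \cite[Section 1]{BKK}; parts (ii) and (iii) are from \cite{DDK}.

\begin{lemma}\label{lem:ft}\
\begin{enumerate}
\item Polycyclic-by-finite groups and arithmetic groups are of finite type. Being of finite type is invariant under commensurability. If a normal subgroup $\Gamma_0\le\Gamma$ is of finite type, then $\Gamma$ is of finite type exactly when $\Gamma/\Gamma_0$ is.
\item If the homotopy fibres of $X\to Y$ are nonempty and of finite type, then $X$ is of finite type exactly when $Y$ is.
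\item A connected space with finitely generated higher homotopy groups is of finite type exactly when its fundamental group is.
\end{enumerate}
\end{lemma}

Call a space \emph{tame} if each component has polycyclic-by-finite fundamental group and finitely generated higher homotopy groups. A tame space with finitely many components is of finite type. A fibration with tame base and fibres has tame total space. By induction over cells, a relative section space over a finite complex with tame fibre is tame.

\subsection{Embeddings}

\begin{theorem}\label{thm:emb}
Let $M$ be a compact $m$-manifold. Let $P\subset M$ be a compact codimension zero submanifold obtained from a collar on $\partial_0P=P\cap\partial M$ by attaching handles of index at most $m-3$.
\begin{enumerate}
\item If $M$ has finite fundamental group, the space $\Emb_{\partial_0}(P,M)$ of embeddings fixed near $\partial_0P$ is tame.
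\item The space of concordance embeddings $P\times I\hookrightarrow M\times I$ fixed near $P\times\{0\}\cup\partial_0P\times I$ is connected. In particular $\pi_0(C(\overline{M\setminus P}))\to\pi_0(C(M))$ is surjective.
\end{enumerate}
\end{theorem}

Part (i) is \cite[Proposition 4.5]{BKK}, a consequence of embedding calculus. Part (ii) is Hudson's theorem \cite{Hudson}, applied to one handle at a time.

\begin{lemma}\label{lem:product}
Let $M$ be a compact connected manifold of dimension $d\ge5$. Its interior contains a compact connected codimension zero submanifold $N\cong L\times I$ such that $\pi_1(N)\cong\pi_1(M)$ and $\overline{M\setminus N}$ is obtained from a collar on $\partial M$ by attaching handles of index at most $d-3$.
\end{lemma}

\begin{proof}
Take a handle decomposition of $M$ with one $0$-handle, and let $N$ be the union of the handles of index at most $2$. We only have to see that $N$ is a product. The $0$- and $1$-handles form $L_1\times I$ for a $1$-handlebody $L_1$, and $\partial L_1\times\{\frac12\}\subset\partial(L_1\times I)$ is an isomorphism on $\pi_1$. Homotopic links of circles are isotopic in dimension at least $4$, so the attaching circles of the $2$-handles can be moved into $\partial L_1\times\{\frac12\}$. As $\pi_1(\rO(d-3))\to\pi_1(\rO(d-2))$ is onto, their framings also come from $\partial L_1$.
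\end{proof}

\subsection{Simplicial and cubical spaces}
A \emph{semi-cubical space} $X$ consists of spaces $X_p$ for $p\ge0$ and face maps $d_i^0,d_i^1\colon X_p\to X_{p-1}$, for $1\le i\le p$, satisfying the cubical identities. Its realisation $|X|$ is glued from the spaces $X_p\times I^p$, with the face $t_i=\epsilon$ attached along $d_i^\epsilon$. It is a model for the homotopy colimit of $X$. We write $\|X_\bullet\|$ for the realisation of a semi-simplicial space. If $X_\bullet$ is augmented over $Y$, the homotopy fibres of $\|X_\bullet\|\to Y$ are the realisations of the levelwise homotopy fibres.

A simplicial complex is \emph{weakly Cohen--Macaulay of dimension $r\le\infty$} if it is $(r-1)$-connected and links of $q$-simplices are $(r-q-2)$-connected. The next lemma isolates an argument from \cite[Section 5]{GRW18}.

\begin{lemma}\label{lem:discrete}
Let $K$ be weakly Cohen--Macaulay of dimension $r$. Suppose its vertex set $K_0$ has a Hausdorff topology for which each set $K_q\subset K_0^{q+1}$ of ordered $q$-simplices is open. Then the realisation of the semi-simplicial space $K_\bullet$ is $(r-1)$-connected.
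\end{lemma}

\begin{proof}
Let $\delta$ denote the discrete topology. By \cite[Proposition 2.14]{RWW}, $\|K^\delta_\bullet\|$ is $(r-1)$-connected, and the analogous statement holds for links. Topologise $D_{p,q}=K_{p+q+1}$ as an open subset of $K_p\times K_q^\delta$. The fibres of $\|D_{p,\bullet}\|\to K_p$ are $(r-p-2)$-connected, so this map is $(r-p-1)$-connected by \cite[Corollary 2.9]{GRW18}. Hence $\|D_{\bullet,\bullet}\|\to\|K_\bullet\|$ is $(r-1)$-connected. Linear interpolation shows that it factors up to homotopy through $\|K^\delta_\bullet\|$.
\end{proof}

A sequence in a module is \emph{unimodular} if it is a basis of a free direct summand. For a finite group $\pi$, the ring $\bZ\pi$ has stable rank at most $2$. Results of Bass \cite[Chapters IV, V]{Bass} and van der Kallen \cite[Theorem 2.6]{vdK} therefore give the following.

\begin{theorem}\label{thm:algebra}
Let $\pi$ be finite, $R=\bZ\pi$, and $g\ge2$. Stably free $R$-modules of rank $g$ are free, and $\GL_g(R)\to\Wh(\pi)$ is surjective. The simplicial complex of unimodular subsets of $R^g$ is weakly Cohen--Macaulay of dimension $g-2$.
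\end{theorem}

\section{Finiteness properties of mapping class groups}

In this section $M$ is a compact connected manifold of dimension $d\ge5$ with nonempty boundary $A$, finite fundamental group $\pi$, and orientation character $w$. Tildes on spaces denote $\pi$-covers.

\begin{theorem}\label{thm:block}
The group $\pi_0(\widetilde{\Diff}_\partial(M))$ of pseudoisotopy classes of diffeomorphisms is of finite type.
\end{theorem}

\subsection{Relative homotopy automorphisms}
Let $t\colon M\to B\rO\to K=\prod_{0<4j\le d}K(\bZ,4j)$ represent the Pontryagin classes. Let $\Gamma'\le\pi_0(\hAut_\partial(M))$ consist of the classes of those $\phi$ for which
\begin{enumerate}[(a)]
\item $\phi$ lifts to an equivariant self-map of $\widetilde M$ that fixes $\widetilde A$ pointwise,
\item $\phi$ is simple, and
\item $t\circ\phi\simeq t$ relative to $A$.
\end{enumerate}
Condition (a) defines a subgroup of finite index, since there are only finitely many homotopy classes of maps $M\to B\pi$ relative to $A$.

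\begin{proposition}\label{prop:haut}
The group $\Gamma'$ is of finite type.
\end{proposition}

We first recall the absolute theory. Let $X=\tau_{\le d+1}M$ be the Postnikov truncation. Let $\Gamma$ be the group of homotopy classes of self-equivalences of $M$ over $B\pi$, which agrees with that of $X$. Let $\Lambda$ be the $\pi$-equivariant minimal model of $\widetilde X$, and $\bfG$ the linear algebraic group of its equivariant automorphisms. Their equivariant homotopy classes are the rational points of a quotient $\overline{\bfG}$ of $\bfG$ by a unipotent subgroup. By Triantafillou \cite{Tri}, the map $\Gamma\to\overline{\bfG}(\bQ)$ has finite kernel and arithmetic image; see the proof of \cite[Proposition 2.1]{BKK}.

Call a subgroup of $\Gamma$ \emph{closed} if it is commensurable with the preimage of an algebraic subgroup of $\overline{\bfG}$. Closed subgroups are of finite type, and an intersection of two closed subgroups is closed. The proof of \cite[Theorem 2.2]{BKK} shows that the subgroup $\Gamma^s$ of simple equivalences is closed.

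\begin{proof}[Proof of Proposition~\ref{prop:haut}]
The lift in (a) is unique, so there is a homomorphism $\Gamma'\to\Gamma$. Its kernel is a subquotient of $\pi_1(\Map_{B\pi}(A,M))$, hence polycyclic-by-finite. To describe its image, consider the homotopy fibre of the composition map,
\[\cF=\hofib_{t|_A}\big(\Map_{B\pi}(A,X)\times\Map(X,K)\longrightarrow\Map(A,K)\big).\]
The inclusion of $A$ and the map $t$, which factors through $X$, give a point $x\in\cF$. The group $\Gamma$ acts on $\pi_0(\cF)$ by $\phi\cdot(i,u)=(\phi i,u\phi^{-1})$. By homotopy extension, the stabiliser of $[x]$ consists of the classes with a representative that fixes $A$ and satisfies (a) and (c). The image of $\Gamma'$ is thus the intersection of this stabiliser with $\Gamma^s$, and it suffices to show that the stabiliser is closed.

Let $\Omega=A_{PL}(\widetilde A)$ and $\Lambda_K=H^*(K;\bQ)$. For a commutative $\bQ$-algebra $\Bbbk$, use the simplicial sets of equivariant cdga maps to define
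\[\cF(\Bbbk)=\hofib\big(\Map_\pi(\Lambda,\Omega\otimes\Bbbk)\times\Map_\pi(\Lambda_K,\Lambda\otimes\Bbbk)\longrightarrow\Map_\pi(\Lambda_K,\Omega\otimes\Bbbk)\big),\]
with fibre taken over a model for $t|_A$. This has a natural action of $\bfG(\Bbbk)$. The space $\cF(\bQ)$ is the analogue of $\cF$ for the fibrewise rationalisation of $X$ and the rationalisation of $K$. So there is a map $\cF\to\cF(\bQ)$, which is $\Gamma$-equivariant on components.

There is a finite tower $\cF=\cF_m\to\dots\to\cF_0=*$. Its first stages are the spaces $\Map_{B\pi}(A,\tau_{\le j}X)$, the next one adds the factor $\Map(X,K)$, and the last is $\cF$. Each $\cF_j$ is the homotopy fibre of a map from $\cF_{j-1}$ to a simplicial abelian group $E_j$. The homotopy groups of $E_j$ are twisted cohomology groups of $A$ or $X$, and are finitely generated. Filtering $\Lambda$ by the degree of its generators gives a corresponding $\bfG(\Bbbk)$-equivariant tower $\cF_j(\Bbbk)$, in which $\pi_*(E_j)$ is replaced by $\pi_*(E_j)\otimes\Bbbk$.

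\smallskip\noindent\emph{Step 1: $\pi_0(\cF)\to\pi_0(\cF(\bQ))$ is finite-to-one.}
By induction, the components of $\cF_j$ are nilpotent and $\cF_j\to\cF_j(\bQ)$ rationalises each of them. The components of $\cF_j$ over a given component of $\cF_{j-1}$, if there are any, form a torsor under the cokernel of $\pi_1(\cF_{j-1})\to\pi_1(E_j)$. This is a finitely generated abelian group, and the corresponding group for $\cF_j(\bQ)$ is its rationalisation. The claim follows by induction.

\smallskip\noindent\emph{Step 2: the stabiliser of $[x]\in\pi_0(\cF(\bQ))$ is algebraic.}
For $a\ge1$, define a group-valued functor by $\bfH_{j,a}(\Bbbk)=\pi_a(\cF_j(\Bbbk)\sslash\bfG(\Bbbk),x)$. We claim that $\bfH_{j,a}$ is a vector group for $a\ge2$, and that $\bfH_{j,1}$ is a linear algebraic group whose map to $\bfG$ has unipotent kernel. This is clear for $j=0$. Writing $U_a=\pi_{a+1}(E_j)$, we have natural exact sequences
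\[\bfH_{j-1,a+1}(\Bbbk)\to U_a\otimes\Bbbk\to\bfH_{j,a}(\Bbbk)\to\bfH_{j-1,a}(\Bbbk)\to U_{a-1}\otimes\Bbbk.\]
By induction and the Yoneda lemma, the outer maps are morphisms of schemes. The first is a homomorphism of vector groups in characteristic zero, so it is linear. The zero locus of the last is a closed subgroup. Hence $\bfH_{j,a}$ is an extension of a closed subgroup of $\bfH_{j-1,a}$ by a vector group, exact on $\Bbbk$-points for every $\Bbbk$. Lifting the universal point splits this extension as a functor to sets, so $\bfH_{j,a}$ is a linear algebraic group. For $a\ge2$ it is commutative and unipotent, hence a vector group. This proves the claim.

The stabiliser of $[x]$ in $\overline{\bfG}(\bQ)$ is the image of $\bfH_{m,1}(\bQ)$. Unipotent groups have trivial first Galois cohomology, so this is the group of rational points of the image of $\bfH_{m,1}\to\overline{\bfG}$. By Step 1, the stabiliser of $[x]\in\pi_0(\cF)$ has finite index in the preimage of this group, so it is closed.
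\end{proof}

\subsection{Proof of Theorem~\ref{thm:block}}
We use the following results of Wall, for which the proofs of \cite[Theorem 2.6, Proposition 2.7]{BKK} give detailed references. The group $\rL_m=\rL^s_m(\bZ\pi,w)$ is finitely generated, and finite if $m$ is odd. If $m$ is even, the multisignature has finite kernel. So the same holds for the map $\sigma$ from $\rL_m$ to the Witt group of $(-1)^{m/2}$-hermitian forms over $(\bR\pi,w)$.

Let $\Delta$ be the image of $\pi_0(\widetilde\Diff_\partial(M))\to\pi_0(\hAut_\partial(M))$. The kernel of this map is a quotient of the structure group $\mathcal S^s_\partial(M\times I)$. That group is polycyclic, by the exact sequence
\[\rL_{d+2}\to\mathcal S^s_\partial(M\times I)\to[\Sigma(M/A),\mathrm G/\rO].\]
It therefore suffices to show that $\Delta$ is commensurable with $\Gamma'$. Diffeomorphisms satisfy (b) and (c), so $\Delta\cap\Gamma'$ has finite index in $\Delta$. It is also the stabiliser of $[\mathrm{id}]$ for the action of $\Gamma'$ on the simple structure set $\mathcal S^s_\partial(M)$. We have to show that this orbit is finite.

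The map $[M/A,\mathrm G/\rO]\to[M/A,B\rO]$ is finite-to-one. It sends the normal invariant of $\phi$ to the difference of $TM$ and $(\phi^{-1})^*TM$ relative to $A$. The fibre of $B\rO\to K$ has finite homotopy groups in degrees at most $d$, so (c) allows only finitely many such differences. Hence $\Gamma'$ has finitely many normal invariants. By the composition formula for normal invariants, those $\phi$ with trivial normal invariant form a subgroup $\Gamma''\le\Gamma'$ of finite index.

For $\phi\in\Gamma''$ we have $[\phi]=y\cdot[\mathrm{id}]$, where $y\in\rL_{d+1}$ is the surgery obstruction of a normal cobordism $W\to M\times I$ from $\mathrm{id}$ to $\phi$. Let $T\le\rL_{d+1}$ be the subgroup of elements that are torsion modulo the image of $\rL_{d+1}(\bZ)$. That image has finite index in $T$ and acts through the finite group $bP_{d+1}$, so $T\cdot[\mathrm{id}]$ is finite. It remains to show that $y\in T$, which is clear for even $d$.

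For odd $d$ we adapt the argument of \cite[Proposition 2.7]{BKK}. If $V$ is a compact $(d+1)$-manifold with a $\pi$-cover and a $w$-twisted orientation, let $\sigma(V)$ be the Witt class of the real intersection form of $\widetilde V$ modulo its radical. The form of $M\times I$ is zero, so $\sigma(y)=\sigma(W)$. By (a), the diffeomorphism $\partial W\cong\partial(M\times I)$ given by the identity on both copies of $M$ respects covers and twisted orientations. We can thus form the closed manifold $V=W\cup-(M\times I)$, and Novikov additivity gives $\sigma(V)=\sigma(y)$. On closed manifolds $\sigma$ is a bordism invariant, and $\Omega^{\mathrm{SO}}_{d+1}\to\Omega_{d+1}(B\pi,w)$ is rationally surjective since $\pi$ is finite. So a nonzero multiple of $\sigma(y)$ is induced from the trivial group, and a further multiple comes from $\rL_{d+1}(\bZ)$. As $\sigma$ has finite kernel, $y\in T$.\qed

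\section{Finiteness properties of concordance spaces}

\begin{theorem}\label{thm:product}
Let $L$ be a compact connected manifold of dimension $2n\ge4$ with finite fundamental group, and let $N=L\times I$. Then $\pi_k(C(N))$ is a finitely generated abelian group for all $k\ge0$.
\end{theorem}

Throughout this section $d=2n+1$, $\pi=\pi_1(L)$, and $R=\bZ\pi$. Relative homology of spaces over $L$ is taken with coefficients in $R$.

\subsection{Manifolds with surgery data}
A \emph{structure} on a manifold $X$ is a stable bundle map $TX\to TL$. We say that $X$ is \emph{$k$-connected over $L$} if the underlying map $X\to L$ is $k$-connected. For $m$-manifolds, a structure is the same as a $\theta_m$-structure, where $\theta_m\colon B_m\to B\rO(m)$ is the homotopy pullback of $L\to B\rO$. The map $B_m\to L$ is $m$-connected and $B_m$ is of finite type. So the Thom spectrum $\MT\theta_m$ has finitely generated homotopy groups, and the components of $\Omega^\infty\MT\theta_m$ have finitely generated homology groups.

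We model moduli spaces of structured manifolds by spaces of submanifolds of $\bR^\infty$, as in \cite[Section 2]{GRW14}. Handles are embedded in $\bR^\infty$ too, and corners are rounded by a fixed model inside each handle. Modifications along disjoint handles then commute strictly. We suppress corners, collars, and lengths of cobordisms from the notation.

A \emph{surgery datum} on a structured $d$-manifold $M$ is an embedding $S^n\times D^{n+1}\hookrightarrow\mathrm{int}(M)$ together with an extension of the structure over a handle $D^{n+1}\times D^{n+1}$ attached along it. It has a class in $\pi_{n+1}(L,M)$, defined up to the action of $\pi_1(M)$. By \cite[Theorem 1.1]{Wall} and general position, every class is represented by a datum whose core sphere avoids any given finite collection of embedded $n$-spheres. Let $\Sur_p(M)$ be the space of $p$-tuples of disjoint surgery data. Forgetting the extensions gives a fibration over an embedding space, whose fibres are empty or products of loop spaces of the stable frame bundle of $L$. As $n\le d-3$, Theorem~\ref{thm:emb} shows that $\Sur_p(M)$ is tame if $\pi_1(M)$ is finite.

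For a closed structured $2n$-manifold $Q$, let $\cZ(Q)_p$ be the moduli space of tuples $(M;e_1,\dots,e_p)$. Here $M$ is a compact structured $d$-manifold with boundary $Q$ that is $n$-connected over $L$, and the $e_i$ are disjoint surgery data. Let $d_i^0$ forget $e_i$ and let $d_i^1$ perform the surgery. The trace of a surgery is obtained from either end by attaching an $(n+1)$-cell, so the result is again $n$-connected over $L$. This defines a semi-cubical space $\cZ(Q)$.

\subsection{Cobordisms with cocores}
A \emph{cobordism on $N$} is a compact structured $(d+1)$-manifold $W$ with $\partial W=\partial_0W\cup\partial_1W$, where $\partial_0W=N\cup\partial N\times I$ has the standard structure. It is \emph{good} if the maps $\partial_1W\to L$ and $\partial_1W\to W$ are $n$-connected. Then $W$ and $\partial_1W$ have fundamental group $\pi$, and $(W,N)$ is $(n-1)$-connected. We set $\rk(W)=(-1)^n\chi(W,N)$.

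A \emph{cocore} in $W$ is an embedding $D^{n+1}\times D^{n+1}\hookrightarrow W\setminus\partial_0W$ that meets $\partial_1W$ exactly in $S^n\times D^{n+1}$. Its \emph{disc} is the image of $D^{n+1}\times\{0\}$. Let $\Coc_p(W)$ be the space of $p$-tuples of disjoint cocores. \emph{Cutting} $W$ along such a tuple means removing it. This gives a cobordism $V$ with $\rk(V)=\rk(W)+p$, from which $W$ is recovered by attaching handles along $p$ surgery data on $\partial_1V$. Each cocore also defines a surgery datum on $\partial_1W$, and $\partial_1V$ is the result of these surgeries. If $W$ is good, excision and the Hurewicz theorem show that $V$ is good and that
\begin{equation}\label{eq:cut}
H_{n+1}(V,\partial_1V)\cong H_{n+1}(W,\partial_1W)/(\text{classes of the discs}).
\end{equation}

Shrinking the second factor shows that the weak homotopy types of our spaces do not change if we only require the discs, or the core spheres, to be disjoint. We make this replacement whenever we apply Lemma~\ref{lem:discrete}.

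\begin{lemma}\label{lem:cocores}
Let $W$ be a good cobordism.
\begin{enumerate}
\item Given finitely many cocores whose discs are in general position, every class in $H_{n+1}(W,\partial_1W)$ is represented by a cocore whose disc is disjoint from theirs.
\item The space $\Coc_p(W)$ is tame.
\item Suppose $W$ is obtained from $N\times I$ by attaching $n$-handles, possibly none. Then the discs of any element of $\Coc_p(W)$ are isotopic to push-ins of small disjoint discs in $\partial_1W$, and $\pi_0(\Coc_p(W))$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), use the Hurewicz theorem to represent the class by a generic immersion $(D^{n+1},S^n)\to(W,\partial_1W)$. Its double points and its intersections with the given discs are isolated, and we remove them as in \cite[Chapter 4]{Wall}. Join such a point to the boundary by an arc in each of the two sheets. Since $\pi_1(W,\partial_1W)$ is trivial, the arcs are two sides of a triangle whose third side lies in $\partial_1W$. Since $n\ge2$, the triangle can be embedded so that it meets the discs only in these arcs. Pushing the new disc across the triangle removes the point.

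For (ii), restrict to the boundary. This is a fibration over $\Emb(\sqcup^pS^n\times D^{n+1},\partial_1W)$. Theorem~\ref{thm:emb}(i) applies to the base, and also to the fibres because $n+1\le(d+1)-3$.

For (iii), general position moves the discs off the cores of the $n$-handles, and hence into a collar of $\partial_1W$. Push a small neighbourhood of the centre of each disc along an arc to the inner end of the collar, and delete its interior. What remains is a concordance, of codimension $n+1\ge3$, that starts at a trivial link. By Theorem~\ref{thm:emb}(ii) it is isotopic to the product concordance, which proves the first claim. Tuples of small discs in the connected manifold $\partial_1W$, and their thickenings, are unique up to isotopy and reflections. This proves the second.
\end{proof}

Call a good cobordism \emph{spherical} if $(W,\partial_1W)$ is $(n+1)$-connected. Let $\cH_p$ be the moduli space of tuples $(W;c_1,\dots,c_p)$ consisting of a good cobordism and disjoint cocores. Let $d_i^0$ forget $c_i$ and let $d_i^1$ cut along it. The semi-cubical space $\cH$ has two semi-cubical subspaces:
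\begin{itemize}
\item $\cH^+$, where the result of cutting along all the $c_i$ is $(n+1)$-connected over $L$;
\item $\cH^-$, where $W$ is spherical and $\rk(W)\ge2$.
\end{itemize}
Passing to $\partial_1W$ gives a map $\partial_1\colon\cH\to\cZ\coloneqq\cZ(\partial N)$.

Let $\cG$ be the moduli space of cobordisms on $L\times[0,t]$, for varying $t$, that are diffeomorphic relative to $\partial_0$ to a product. The space of structures on such a cobordism is contractible, so $\cG\simeq BC(N)$. Juxtaposition in the direction of $[0,t]$ makes $\cG$ a connected monoid. Letting the length of $N=L\times I$ vary as well, we obtain an action of $\cG$ on $\cH$ that preserves $\cH^\pm$. Acting on the vertex $N\times I$ gives an \emph{orbit map} $\cG\to|\cH^+|\subset|\cH|$.

\subsection{The structure of the proof}
Theorem~\ref{thm:product} rests on four assertions, which we prove afterwards.
\begin{enumerate}[label=\textbf{(A\,\arabic*)},ref=(A\,\arabic*)]
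\item\label{A1} For $k\ge1$, the image of $\pi_k(\cG)\to\pi_k(|\cZ|)$ is finitely generated.
\item\label{A2} For $k\ge1$, the image of $\pi_k(\cG)\to H_k(|\cH|;\bZ)$ is finitely generated.
\item\label{A3} The inclusion $|\cH^-|\subset|\cH|$ is a weak equivalence.
\item\label{A4} The homotopy quotient $|\cH^-|\sslash\cG$ is of finite type.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:product} from these assertions]
As $\cG\simeq BC(N)$ is a connected monoid, it is a simple space. Suppose $k\ge1$ and that $\pi_i(\cG)$ is finitely generated for $i<k$. By Serre's form of the Hurewicz theorem, $H_i(\cG;\bZ)$ is finitely generated for $i<k$, and $\pi_k(\cG)\to H_k(\cG;\bZ)$ has finitely generated kernel.

Consider the Serre spectral sequence of $\cG\to|\cH|\to|\cH|\sslash\cG$ over the component of $N\times I$. Its coefficients are untwisted because $\cG$ is connected. The base is of finite type by \ref{A3} and \ref{A4}, so $E^2_{p,q}$ is finitely generated for $q<k$. Hence $H_k(\cG;\bZ)\to H_k(|\cH|;\bZ)$ has finitely generated kernel. Together with \ref{A2}, this shows that $\pi_k(\cG)$ is finitely generated.
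\end{proof}

\subsection*{Assertion \ref{A1}: the orbit map to $|\cZ|$}
Let $\cC$ be the subcategory of the $d$-dimensional $\theta_d$-cobordism category that has all objects, and whose morphisms $c\colon Q\leadsto Q'$ are those with $(c,Q)$ $(n-1)$-connected. By \cite[Theorem 3.1]{GRW14}, restricting to cobordisms that are $\kappa$-connected relative to a specified end does not change the classifying space if $2\kappa\le d-2$. With \cite{GMTW} this gives
\begin{equation}\label{eq:cob}
B\cC\simeq\Omega^{\infty-1}\MT\theta_d.
\end{equation}
If $M$ is $n$-connected over $L$, then so is $M\cup_Qc$, since $M\to M\cup_Qc$ is $(n-1)$-connected. Gluing therefore makes $Q\mapsto|\cZ(Q)|$ a functor from $\cC$, viewed as an $\infty$-category, to spaces.

\begin{proposition}\label{prop:invert}
Every morphism $c$ of $\cC$ induces a weak equivalence $c_*\colon|\cZ(Q)|\to|\cZ(Q')|$.
\end{proposition}

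\begin{proof}
Since $n-1\le d-4$, the cobordism $c$ has a handle decomposition relative to $Q$ with all indices at least $n$ \cite[Theorem 3]{WallGC}. Cylinders induce equivalences, so it suffices to treat elementary cobordisms of index $j\ge n$.

\smallskip\noindent\emph{Step 1: the middle indices.}
Let $f\colon Q'\leadsto Q$ be an elementary cobordism of index $n+1$. Its reverse $\bar f$ has index $n$. The composite $\bar f\circ f$ is obtained from $Q'\times I$ by surgery on the attaching sphere of $f$. The trace of this surgery is diffeomorphic to $f\times I$. It deformation retracts to the union of $Q'\times I$, the sides, and either one of $f$ and $\bar f$. Hence a structure on either of $f$ and $\bar f$ extends over the trace. This yields a structure on the other, and a surgery datum $e$ on $Q'\times I$ that produces $\bar f\circ f$.

Glue $Q'\times I$ to each cube of $\cZ(Q')$ and append $e$ to its list of surgery data, with coordinate running from $0$ to $1$. This is a homotopy from $(Q'\times I)_*$ to $\bar f_*f_*$. So $f_*$ has a left homotopy inverse. Moreover, the case $j=n$ follows from the case $j=n+1$.

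\smallskip\noindent\emph{Step 2: a resolution.}
Let $h\colon Q'\leadsto Q$ be elementary of index $j\ge n+1$, and put $i=d-j\le n$. Seen from $Q$, it is a collar with a handle $D^i\times D^j$ attached. Choose disjoint discs $\Delta_1,\Delta_2,\ldots$ in the interior of $D^j$. For a nonempty finite sequence $\sigma$ of distinct positive integers, let $h_\sigma\colon Q_\sigma\leadsto Q$ be the part of $h$ made of the collar and the handles $D^i\times\Delta_a$ for $a\in\sigma$.

Given $(M;e_1,\dots,e_p)\in\cZ(Q)_p$, a \emph{filling with label $a$} is an embedding $D^i\times\Delta_a\hookrightarrow M$ that extends the attaching map and misses the surgery data, together with a homotopy, relative to the attaching region, from the induced structure to the given one. Fillings exist for every label. Indeed, $\pi_i(L,M)=0$, so the structure on the handle lifts to a stable bundle map to $TM$. This destabilises because $\rO/\rO(d)$ is $(d-1)$-connected, and the Smale--Hirsch theorem gives an immersion. Since $i+n<d$, general position makes its core embedded and disjoint from the surgery spheres and from the cores of any finite set of other fillings.

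Consider the complex whose simplices are the sets of fillings with distinct labels and disjoint cores. Each finite subcomplex of it, or of a link in it, lies in a cone. So it is weakly Cohen--Macaulay of infinite dimension. Let $\cZ_\sigma$ be the semi-cubical space of cubes of $\cZ(Q)$ equipped with disjoint fillings labelled by $\sigma$. Lemma~\ref{lem:discrete}, applied in each cubical degree, shows that
\begin{equation}\label{eq:resolution}
\Big\|\,[q]\mapsto\bigsqcup_{|\sigma|=q+1}|\cZ_\sigma|\,\Big\|\longrightarrow|\cZ(Q)|
\end{equation}
is a weak equivalence. The inclusion of the complement of the fillings is $n$-connected. Removing them therefore gives an equivalence $\cZ_\sigma\simeq\cZ(Q_\sigma)$, under which the map to $\cZ(Q)$ is gluing on $h_\sigma$.

\smallskip\noindent\emph{Step 3: induction on $j\ge n+1$.}
Suppose $\tau\neq\varnothing$ is obtained from $\sigma$ by deleting $a$. The corresponding face map in \eqref{eq:resolution} is $f_*$, where $f=\overline{h_\sigma\setminus h_\tau}$ is elementary of index $j$. Pick $b\in\tau$, and join $\Delta_a$ to $\Delta_b$ by a $1$-handle in $D^j$ that misses the other discs of $\sigma$. Adding its product with $D^i$ enlarges $h_\sigma$ to a cobordism $h'\subset h$, and $h_\tau\subset h'$ is an isotopy equivalence. Thus $u=\overline{h'\setminus h_\sigma}$ is a structured elementary cobordism of index $j-1$ for which $f\circ u$ is a cylinder.

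If $j=n+1$, then $f_*$ has a right homotopy inverse, and a left one by Step 1. If $j>n+1$, then $u_*$ is an equivalence by induction. In both cases $f_*$ is an equivalence. The semi-simplicial set of all $\sigma$ is contractible, so the inclusion of $|\cZ_{(1)}|$ into the source of \eqref{eq:resolution} is an equivalence. Since $h_{(1)}\subset h$ is an isotopy equivalence, $h_*$ is an equivalence.
\end{proof}

By the proposition, our functor factors through the groupoid $B\cC$. So the action of the endomorphisms $\cC(\partial N,\partial N)$ on $|\cZ|$ factors through $\Omega B\cC$. Now view $L$ as the end of $N$ at which $\cG$ acts. For $W\in\cG$, the union of $\partial_1W$ with the cylinder on $\overline{\partial N\setminus L}$ is an endomorphism of $\partial N$. It lies in $\cC$, being diffeomorphic to a cylinder. Up to adding a collar, the map $\cG\to|\cZ|$ glues this endomorphism to $N$. Hence $\pi_k(\cG)\to\pi_k(|\cZ|)$ factors through $\pi_{k+1}(B\cC)$, which is finitely generated abelian by \eqref{eq:cob}. This proves \ref{A1}.

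\subsection*{Assertion \ref{A2}: the orbit map to $|\cH|$}
For a nonempty closed structured $d$-manifold $Y$, let $\cN(Y)$ be the moduli space of compact structured manifolds with boundary $Y$ that are $(n+1)$-connected over $L$. Let $\cN_\infty(Y)$ be the homotopy colimit obtained by repeatedly gluing on $(Y\times I)\sharp(S^{n+1}\times S^{n+1})$, with the standard structure on the second summand.

\begin{theorem}[{Galatius--Randal-Williams \cite[Theorems 1.2, 1.5]{GRW17}}]\label{thm:GRW}
Gluing on a structured cobordism $Y\leadsto Y'$ that is $n$-connected relative to $Y$, and a product where the stabilisation takes place, induces a homology isomorphism $\cN_\infty(Y)\to\cN_\infty(Y')$. If $\cN(Y)$ is nonempty, there is a homology isomorphism $\cN_\infty(Y)\to\Omega^\infty\MT\theta_{d+1}$.
\end{theorem}

Cutting along all cocores identifies the homotopy fibre of $\cH^+_p\to\cZ_p$ over $(M;e_1,\dots,e_p)$ with $\cN(N\cup\partial N\times I\cup M')$, where $M'$ is the result of all $p$ surgeries. On these fibres, $d_i^1$ induces an equivalence and $d_i^0$ attaches an $(n+1)$-handle.

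Let $T$ be the connected sum of the product cobordism on $L\times[0,1]$ with $S^{n+1}\times S^{n+1}$. Juxtaposition with $T$ is a self-map $s$ of $\cH^+$. It covers the addition of a collar on $\cZ$, and it induces the above stabilisation on fibres. Its mapping telescope $\cH^+_\infty$ therefore maps to $\cZ$ with levelwise homotopy fibres of the form $\cN_\infty(Y)$.

The cobordism $T$ is obtained from a product by attaching two $(n+1)$-handles along a Hopf link. Append their cocores to each cube, with coordinates running from $0$ to $1$. This is a homotopy from $|s|$ to the action of a point of the connected monoid $\cG$. Hence $|\cH^+|\to|\cH^+_\infty|$ is a weak equivalence.

Apply Bousfield's localisation at integral homology \cite{Bousfield} fibrewise, to obtain a factorisation $\cH^+_\infty\to E\to\cZ$. The first map is a levelwise homology isomorphism, so $H_*(|\cH^+|;\bZ)\cong H_*(|E|;\bZ)$. By Theorem~\ref{thm:GRW}, all face maps induce weak equivalences on the homotopy fibres of $E\to\cZ$. The homotopy fibre $F$ of $|E|\to|\cZ|$ over $N$ thus agrees with that of $E_0\to\cZ_0$. It has the homology of $\Omega^\infty\MT\theta_{d+1}$, so each of its components has finitely generated homology groups.

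Let $J$ be the kernel of $\pi_k(\cG)\to\pi_k(|\cZ|)$. The image of $J$ in $\pi_k(|E|)$ comes from $\pi_k(F)$. So its image in $H_k(|E|;\bZ)$ comes from the homology of one component of $F$, and is finitely generated. By \ref{A1}, $\pi_k(\cG)/J$ is finitely generated too. Hence $\pi_k(\cG)$ has finitely generated image in $H_k(|\cH^+|;\bZ)$, and therefore in $H_k(|\cH|;\bZ)$.

\subsection*{Assertion \ref{A3}: deforming $|\cH|$ into $|\cH^-|$}
A \emph{spanning system} for $(W;c)\in\cH_p$ is a nonempty tuple $D$ of at least $2-\rk(W)$ cocores, disjoint from each other and from $c=(c_1,\dots,c_p)$, whose classes generate $H_{n+1}(W,\partial_1W)$. By \eqref{eq:cut}, cutting along $D$ gives a spherical cobordism of rank at least $2$. Also, $D$ remains a spanning system after applying any face map. Let $X_{p,q}$ be the space of $(W;c)\in\cH_p$ with pairwise disjoint spanning systems $D_0,\dots,D_q$.

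\begin{lemma}
The map $\|X_{p,\bullet}\|\to\cH_p$ is a weak equivalence.
\end{lemma}

\begin{proof}
Fix $(W;c)$, and let $K$ be the complex whose simplices are the sets of spanning systems with disjoint discs. Its links are complexes of the same kind, for larger $c$. By Lemma~\ref{lem:discrete} it suffices to show that $K$ is contractible.

Let $K'\subset K$ be a finite subcomplex, possibly empty. For each of its vertices $D$, choose a nearby parallel copy $D'$, and perturb these copies so that all their discs are in general position. If they are close enough to the originals, then $\{D_0,\dots,D_q,D'_0,\dots,D'_q\}$ is a simplex of $K$ whenever $\{D_0,\dots,D_q\}$ is a simplex of $K'$. So the inclusion of $K'$ is homotopic to the map $D\mapsto D'$. The module $H_{n+1}(W,\partial_1W)$ is finitely generated, so repeated use of Lemma~\ref{lem:cocores}(i) gives a spanning system disjoint from all the $D'$. Thus $K$ is nonempty and the inclusion of $K'$ is nullhomotopic.
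\end{proof}

Let $X$ be the realisation of $X_{\bullet,\bullet}$ in both directions, and let $X^-$ be the part lying over $|\cH^-|$. By the lemma, the projection $h_0\colon(X,X^-)\to(|\cH|,|\cH^-|)$ is a weak equivalence on both spaces. Consider a point $(W;c;D_0,\dots,D_q)$ of $X$ with coordinates $t\in I^p$ and $s\in\Delta^q$. For $\lambda\in I$, let $h_\lambda$ send it to the cube $(W;c,D_0,\dots,D_q)$ of $\cH$, where $c$ keeps the coordinates $t$ and every cocore of $D_a$ has coordinate
\[\lambda\, s_a/\max(s_0,\dots,s_q).\]
This respects all face identifications, so it defines a homotopy of maps of pairs. When $\lambda=1$, some $D_a$ has coordinate $1$ and is therefore cut, so $h_1$ takes values in $|\cH^-|$. The composites of $h_1\colon X\to|\cH^-|$ with $X^-\subset X$ and with $|\cH^-|\subset|\cH|$ are both weak equivalences. Hence $h_1$ is one, and \ref{A3} follows.

\subsection*{Assertion \ref{A4}: the quotient $|\cH^-|\sslash\cG$}
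By Poincar\'e duality and \cite[Lemma 2.3]{Wall}, a good cobordism $V$ is spherical if and only if $H_*(V,N)$ is concentrated in degree $n$ and projective. In that case $K(V)\coloneqq H_n(V,N)$ is stably free of rank $\rk(V)$, and
\[\pi_{n+1}(L,\partial_1V)\cong\pi_{n+1}(L,V)\cong K(V).\]
Attaching handles to a spherical $V$ along an element of $\Sur_p(\partial_1V)$ gives a good cobordism $W$, with an exact sequence
\[0\to H_{n+1}(W,N)\to R^p\to K(V)\to H_n(W,N)\to0.\]
So $W$ is spherical exactly when the classes of the surgery data form a unimodular sequence in $K(V)$.

For $g\ge2$, let $\cM_g\subset\cH^-_0$ be the space of spherical cobordisms of rank $g$. Cutting $N\times I$ along $g$ cocores gives a point $W_g\in\cM_g$. By Lemma~\ref{lem:cocores}(iii) its component does not depend on the cocores, and $W_g$ is the boundary connected sum of $N\times I$ with $g$ copies of $S^n\times D^{n+2}$.

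\begin{lemma}\label{lem:Mg}
The space $\cM_g$ is connected, and the action on $K(W_g)\cong R^g$ fits into an exact sequence
\[\pi_0(C(\partial_1W_g))\longrightarrow\pi_1(\cM_g)\overset{\rho}{\longrightarrow}\GL_g(R)\longrightarrow\Wh(\pi).\]
\end{lemma}

\begin{proof}
For $V\in\cM_g$, the module $K(V)$ is free by Theorem~\ref{thm:algebra}. Attaching handles along surgery data that represent a basis gives an $h$-cobordism on $N$. As $\GL_g(R)\to\Wh(\pi)$ is onto, we can choose the basis so that the torsion vanishes. By the $s$-cobordism theorem, $V$ is then obtained by cutting a product, so it lies in the component of $W_g$.

Write $W=W_g$. Let $\Str(W)$ be the space of structures that are standard on $\partial_0W$, and let $\ell$ be the given one. Pulling back $\ell$ defines maps
\[\Diff_{\partial_0}(W)\longrightarrow\Emb_{\partial_0}(W,W)\longrightarrow\mathrm{Bun}^s_{\partial_0}(TW,TW)\longrightarrow\Str(W),\]
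where $\mathrm{Bun}^s$ denotes stable bundle maps. The homotopy fibre of the whole composite over $\ell$ is $\Omega\cM_g$. Let $\cE$ be the homotopy fibre of the composite of the last two maps.

Relative to $\partial_0W$, the $(2n+2)$-manifold $W$ consists of $g$ handles of index $n$. So the middle map is $1$-connected, by general position and the Smale--Hirsch theorem. The last map is a base change of $\Map_{\partial_0}(W,W)\to\Map_{\partial_0}(W,L)$. Hence $\pi_0(\cE)\cong\pi_{n+1}(L,W)^g\cong K(W)^g$, the bijection being given by the effect on the classes of the $g$ handles. In other words, $\pi_0(\cE)\cong\mathrm{End}_R(K(W))$.

If a self-embedding induces an automorphism $\alpha$ of $K(W)$, its complement is an $h$-cobordism with torsion $\pm[\alpha]$. So it is isotopic to a diffeomorphism exactly when $[\alpha]=0$ in $\Wh(\pi)$. By isotopy extension, the homotopy fibre of $\Omega\cM_g\to\cE$ over the identity is $C(\partial_1W)$. This gives the exact sequence.
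\end{proof}

\begin{lemma}\label{lem:Mg-finite}
The space $\cM_g\sslash\cG$ is of finite type.
\end{lemma}

\begin{proof}
Let $Y\subset\cH_g$ be the subspace where the cobordism is diffeomorphic to a product. Forgetting the cocores maps $Y$ to the component of $N\times I$ in $\cH_0$. The orbit map identifies that component with $\cG$, so $Y\sslash\cG\simeq\Coc_g(N\times I)$ is tame. Cutting gives an equivariant map $Y\to\cM_g$. Its homotopy fibre is a nonempty union of components of $\Sur_g(\partial_1W_g)$, hence tame. It follows that the higher homotopy groups of $\cM_g\sslash\cG$ are finitely generated.

The group $\pi_1(\cM_g\sslash\cG)$ is the quotient of $\pi_1(\cM_g)$ by the image of $\pi_1(\cG)$, on which $\rho$ is trivial. Let $e\in\Sur_g(\partial_1W_g)$ be the data that recover $N\times I$ from $W_g$. By Lemma~\ref{lem:Mg}, an element of $\ker(\rho)$ comes from a concordance of $\partial_1W_g$. By Theorem~\ref{thm:emb}(ii) we may assume that this concordance is the identity over the image of $e$, and then the element lifts to $\pi_1(Y)$. So the kernel of $\rho$ on $\pi_1(\cM_g\sslash\cG)$ lies in the image of $\pi_1(Y\sslash\cG)$, and is polycyclic-by-finite.

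The image of $\rho$ is $\ker(\GL_g(R)\to\Wh(\pi))$. As $\pm\pi$ and $SK_1(R)$ are finite, this is commensurable with the kernel of the reduced norm $\GL_g(R)\to Z(\bQ\pi)^\times$, which is an arithmetic group (compare the proof of \cite[Theorem 2.2]{BKK}). Lemma~\ref{lem:ft} finishes the proof.
\end{proof}

For $0\le p\le g-2$, let $E_{g,p}\subset\cH^-_p$ be the subspace where $\rk(W)=g-p$. Forgetting the cocores gives an equivariant map $E_{g,p}\to\cM_{g-p}$ with homotopy fibre $\Coc_p(W_{g-p})$. This fibre is of finite type by Lemma~\ref{lem:cocores}, so $E_{g,p}\sslash\cG$ is of finite type by Lemma~\ref{lem:Mg-finite}.

The maps $d_i^1$ preserve $g$, and the maps $d_i^0$ lower it by one. So the finitely many spaces $E_{g',p}$ with $g'\le g$ form a semi-cubical subspace of $\cH^-$. Let $F_g$ be its realisation. Then $F_g\sslash\cG$ is of finite type, being a finite homotopy colimit of spaces of finite type. The $F_g$ exhaust $|\cH^-|$, so the next lemma implies \ref{A4}.

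\begin{lemma}
For $g\ge3$, the inclusion $F_{g-1}\subset F_g$ is $(g-3)$-connected.
\end{lemma}

\begin{proof}
The maps $d_i^1$ make $E_{g,\bullet+1}$ a semi-simplicial space augmented over $\cM_g$. The cube $I^p$ is a cone with apex $(1,\dots,1)$ on the union of the faces $t_i=0$. We identify this union with $\Delta^{p-1}$ by $s_i=(1-t_i)/\sum_j(1-t_j)$. This exhibits $F_g$ as the homotopy pushout of
\[\cM_g\longleftarrow\|E_{g,\bullet+1}\|\longrightarrow F_{g-1}.\]
It suffices to show that the homotopy fibre of the left map over $V$ is $(g-4)$-connected.

Let $U$ be the complex whose simplices are the sets of surgery data on $\partial_1V$ with disjoint core spheres and unimodular classes in $K(V)$. By the discussion before Lemma~\ref{lem:Mg}, the homotopy fibre is the $(g-3)$-skeleton of $\|U_\bullet\|$. By Lemma~\ref{lem:discrete}, it is enough to show that $U$ is weakly Cohen--Macaulay of dimension $g-2$.

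Take a simplicial map $\partial I^m\to U$ with $m\le g-2$. Passing to classes, with a choice of representative of each $\pi$-orbit, gives a map to the complex of unimodular subsets of $K(V)\cong R^g$. By Theorem~\ref{thm:algebra} and \cite[Theorem 2.4]{GRW18}, this extends to a simplicial map on a triangulation of $I^m$ with two properties. The star of each interior vertex meets $\partial I^m$ in at most a single simplex, and no interior vertex has the same image as one of its neighbours. Represent the images of the interior vertices, one at a time, by surgery data whose core spheres avoid all those chosen before, including those on $\partial I^m$. This extends the given map to $I^m\to U$.

The same argument applies to the link of a $q$-simplex with $m\le g-q-3$, if we also avoid the spheres of that simplex.
\end{proof}

This completes the proof of Theorem~\ref{thm:product}.

\section{Finiteness properties of diffeomorphism groups}

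We use one more result from \cite{BKK}.

\begin{theorem}[{\cite[Theorem 6.1]{BKK}}]\label{thm:even}
If $M$ is compact of even dimension at least $6$ and has finite fundamental group, then $\pi_k(\Diff_\partial(M))$ is finitely generated for $k\ge1$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:conc}]
The product of the diffeomorphism groups of the components of $M$ has finite index in $\Diff_\partial(M)$, and $C(M)$ is a product over the components. So we may assume that $M$ is connected. Choose $N\cong L\times I$ inside $M$ as in Lemma~\ref{lem:product}.

\smallskip\noindent\emph{Step 1: $\pi_0(C(M))$ is finitely generated abelian.}
For odd $d$, it is a quotient of $\pi_0(C(N))$ by Theorem~\ref{thm:emb}(ii), so Theorem~\ref{thm:product} applies. For $d\ge6$ the claim is known. By \cite{HW,Igusa}, the group is abelian and is an extension of a quotient of $K_2(\bZ[\pi_1M])$ by a quotient of $(\bZ/2\oplus\pi_2M)[\pi_1M]$. Both are finitely generated; see the proof of \cite[Theorem 2.6]{BKK}.

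\smallskip\noindent\emph{Step 2: $\pi_0(\Diff_\partial(M))$ is of finite type.}
If $\partial M\ne\varnothing$, this follows from Step 1, Theorem~\ref{thm:block}, and the exact sequence
\[\pi_0(C(M))\longrightarrow\pi_0(\Diff_\partial(M))\longrightarrow\pi_0(\widetilde\Diff_\partial(M))\longrightarrow1.\]
If $M$ is closed, use the fibre sequence $\Diff_\partial(M\setminus\mathrm{int}(D^d))\to\Diff(M)\to\Emb(D^d,M)$. Its base is equivalent to the frame bundle of $M$, which has finite $\pi_0$ and $\pi_1$.

\smallskip\noindent\emph{Step 3: $\pi_k(\Diff_\partial(M))$ is finitely generated for $k\ge1$.}
By Theorem~\ref{thm:even} we may assume that $d$ is odd. Consider the fibre sequences
\begin{gather*}
\Diff_\partial(N\times I)\longrightarrow C(N)\longrightarrow\Diff_\partial(N),\\
\Diff_\partial(N)\longrightarrow\Diff_\partial(M)\longrightarrow\Emb_{\partial M}(\overline{M\setminus N},M).
\end{gather*}
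The group $\pi_0(\Diff_\partial(N\times I))$ is abelian by the Eckmann--Hilton argument, and finitely generated by Step 2. The other homotopy groups of $\Diff_\partial(N\times I)$ are finitely generated by Theorem~\ref{thm:even}. So Theorem~\ref{thm:product} and the first sequence give the claim for $N$. The base of the second sequence is tame by Theorem~\ref{thm:emb}(i), which gives the claim for $M$.

\smallskip
Theorem~\ref{thm:main} follows from Steps 2 and 3 and Lemma~\ref{lem:ft}(iii). Theorem~\ref{thm:conc} is Step 1 for $k=0$. For $k\ge1$ it follows from Step 3 and the fibre sequence $\Diff_\partial(M\times I)\to C(M)\to\Diff_\partial(M)$.
\end{proof}

\section{Variants and applications of Theorem~\ref{thm:main}}\label{sec:variants}

The deductions in this section follow \cite{Kupers} and \cite[Section 6]{BKK}.

\subsection{Homeomorphisms}

\begin{theorem}
For $d\ge5$, the homotopy groups of $\Top(d)$ are finitely generated. For $M$ as in Theorem~\ref{thm:main}, the space $B\Homeo_\partial(M)$ and its homotopy groups are of finite type.
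\end{theorem}

\begin{proof}
We use smoothing theory \cite[Essay V]{KS}. The group $\pi_k(\Top(d)/\rO(d))$ is finite for $k\le d$, and isomorphic to $\pi_{k-d}(B\Diff_\partial(D^d))$ for $k>d$. So Theorem~\ref{thm:main} gives the first claim.

The homotopy fibre of $B\Diff_\partial(M)\to B\Homeo_\partial(M)$ is a union of components of a relative section space over $M$ with fibre $\Top(d)/\rO(d)$. By the previous paragraph it is tame and has finitely many components. The second claim follows from Theorem~\ref{thm:main}, Lemma~\ref{lem:ft}, and the long exact sequence.
\end{proof}

\subsection{Embedding spaces}

\begin{theorem}
Let $M$ be a compact manifold of dimension at least $5$, and $P\subset\mathrm{int}(M)$ a compact submanifold of any codimension. If $M$ and $M\setminus P$ have finite fundamental groups, then $\pi_k(\Emb(P,M),\mathrm{inc})$ is finitely generated for $k\ge2$.
\end{theorem}

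\begin{proof}
Let $\nu$ be a closed tubular neighbourhood of $P$. Theorem~\ref{thm:main} applies to the first two terms of the fibre sequence $\Diff_\partial(\overline{M\setminus\nu})\to\Diff_\partial(M)\to\Emb(\nu,M)$, which gives the claim for $\nu$. The homotopy fibre of $\Emb(\nu,M)\to\Emb(P,M)$ over the inclusion is the space of automorphisms of the normal bundle. This is tame, so the claim follows for $P$.
\end{proof}

\end{document}
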